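\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\bl}{\mathbf l}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{A doubly exponential upper bound for van der Waerden numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{van der Waerden number} $w(k)$ is the least $N$ for which $\{1,\ldots,N\}$ cannot be split into two sets free of $k$-term arithmetic progressions. We prove that $w(k)\leq 2^{2^{O(k^8)}}$. This removes three exponentials from the bound that Gowers proved in 2001. The same bound holds in Szemer\'edi's theorem for any fixed density. The proof uses neither uniformity norms nor a Freiman-type theorem.
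\end{abstract}

\section{Introduction}

Van der Waerden's theorem \cite{vdW} says that if $N$ is large in terms of $k$, then one class of any two-coloring of $\{1,\ldots,N\}$ contains a $k$-term arithmetic progression ($k$-AP). The least such $N$ is denoted $w(k)$. Determining its rate of growth is one of the oldest problems in Ramsey theory.

Exponential lower bounds go back to Erd\H{o}s and Rado \cite{ER}. Campos, Fox, and Schildkraut \cite{CFS}, building on a construction of Berlekamp \cite{Ber}, recently showed that $w(k)\geq(1-o(1))k2^{k-1}$. Fox and Hunter \cite{FH} obtained superexponential growth for three colors, and OpenAI \cite{OAI1} then proved $w(k)>k^{ck}$ for large $k$, answering a question of Erd\H{o}s.

The upper bounds are far larger. Van der Waerden's argument gives a bound of Ackermann type, and Shelah \cite{She} found a primitive recursive one in 1988. Erd\H{o}s and Tur\'an \cite{ET} had proposed to attack the problem through the density statement that became Szemer\'edi's theorem \cite{Sze}. Gowers \cite{Gow} carried out this plan in 2001 and obtained
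\[w(k)\leq 2^{2^{2^{2^{2^{k+9}}}}}.\]
For fixed $k$, the dependence on the density has since been greatly improved \cite{GT,KM,LSS,OAI2}, but these works do not bound the dependence on $k$. To our knowledge, Gowers's bound on $w(k)$ is the best in the literature.

We lower the height of this tower from five to two.

\begin{thm}\label{main}
There is an absolute constant $C$ such that $w(k)\leq 2^{2^{Ck^8}}$ for all $k$.
\end{thm}

This is a consequence of the following form of Szemer\'edi's theorem.

\begin{thm}\label{density}
There is an absolute constant $C$ such that the following holds for all $k\geq3$ and $0<\delta\leq1$. If $N\geq\exp\exp\big(Ck^8\log^2(2/\delta)\big)$, then every subset of $\{1,\ldots,N\}$ of size at least $\delta N$ contains a $k$-AP.
\end{thm}

Like Gowers, we increase the density on a long progression, which we find by showing that certain frequencies vary multilinearly. As in \cite{GT,LSS}, we treat many frequencies at once, so that the increments are large. The new feature is that the inductions on $k$ never raise a complexity or error parameter to a power at each step. Even squaring $k$ times, as the usual Cauchy--Schwarz argument does, would cost a third exponential.

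\medskip
\noindent\textbf{AI Use.} The proof and the text were produced by an AI system.

\section{The proof}

We begin with some conventions. Logarithms and entropies are natural. Implied constants are absolute, and $C$ is a sufficiently large absolute constant that may change from line to line. We write $[L]=\{0,\ldots,L-1\}$ and identify $\ZZ_N=\ZZ/N\ZZ$ with $[N]$. An $\ell$-AP in $[N]$ is always a progression of integers. Let $\TT=\RR/\ZZ$, let $\|\theta\|$ be the distance from $\theta\in\TT$ to $0$, and let $e(\theta)=e^{2\pi i\theta}$. A function \emph{has $M$ bits} if it takes at most $2^M$ values.

Random choices are uniform and independent unless we say otherwise. Two distributions are \emph{$\eta$-close} if their total variation distance is at most $\eta$. We will use a standard consequence of Hoeffding's lemma: if each of $X_1,\ldots,X_T$ is an average of $m$ independent $[0,1]$-valued random variables, then
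\begin{equation}\label{eq:max}
\EE\max_i|X_i-\EE X_i|\leq\sqrt{\log(2T)/(2m)}.
\end{equation}

Let $N$ be prime and $k\geq3$. A \emph{dual function} is a convex combination of functions of the form
\[x\mapsto\EE_{d\in\ZZ_N}f_0(d)\prod_{i=1}^{k-1}f_i(x+a_id),\]
where $a_i\in\ZZ_N\setminus\{0\}$ and $f_i\colon\ZZ_N\to\{0,1\}$. Allowing the $f_i$ to take values in $[0,1]$ gives the same class. Our main task is to show that dual functions are nearly constant on long progressions.

\begin{lemma}\label{dual}
Let $0<\eta\leq2^{-10k}$, $\ell\geq2$, and $\log N\geq\eta^{-Ck^6}\log\ell$. For every dual function $D$, there are disjoint $\ell$-APs covering all but $2\eta N$ elements of $[N]$, and a function $D'$ that is constant on each of them and zero elsewhere, such that $\EE|D-D'|\leq3\eta$.
\end{lemma}

A density increment follows by the minimax argument of \cite{Gow2,RTTV}.

\begin{lemma}\label{increment}
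Let $N$ be prime, and let $A\subseteq[N]$ have density $\alpha>0$ and contain no $k$-AP. If $\ell\geq2$ and $\log N\geq(2/\alpha)^{Ck^7}\log\ell$, then $A$ has density greater than $\alpha'=(1+\frac1{8k})\alpha$ in some $\ell$-AP.
\end{lemma}
\begin{proof}
Suppose not. Put $\beta=(\alpha/2)^k$ and $\eta=\beta^{10}$. Let $\mathcal G$ be the set of functions $g\colon\ZZ_N\to[0,\min(1,\alpha')]$ with $\EE g\geq\alpha-2\eta$. Given a dual function $D$, apply Lemma~\ref{dual}, and let $g$ equal the density of $A$ on each of the resulting progressions and zero elsewhere. Then $g\in\mathcal G$ and $\EE(g-1_A)D'=0$, so $\EE(g-1_A)D\leq3\eta$. By the minimax theorem, a single $g\in\mathcal G$ satisfies this inequality for every $D$.

Let $H=\lfloor\beta N/(4k)\rfloor\geq\beta N/(8k)$, and put $T(f)=\EE_{x,d\in\ZZ_N}1_{1\leq d\leq H}\prod_{i\in[k]}f(x+id)$. Replacing $g$ by $1_A$ one factor at a time gives $T(g)-T(1_A)\leq3k\eta$. Since $\EE(\alpha'-g)\leq\alpha/(4k)$, we have $\PP(g<\alpha/2)\leq1/(2k)$, and so $T(g)\geq(H/N)\beta/2$. Every progression counted by $T(1_A)$ wraps around, so $T(1_A)\leq(H/N)(kH/N)\leq(H/N)\beta/4$. Thus $3k\eta\geq\beta^2/(32k)$, which is false as $\beta\leq2^{-k}$.
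\end{proof}

Here is an outline of the proof of Lemma~\ref{dual}. We first show that $D(x)$ can be predicted from a small amount of information at each of the other vertices of a random $(k-1)$-dimensional parallelepiped through $x$. We then remove the directions of the parallelepiped one at a time. If the other directions $h$ are fixed, the last direction becomes unnecessary on progressions of difference $q$, provided that $q$ nearly annihilates a certain set $\Theta(h)\subseteq\TT$. For instance, if $D(x)$ is a function of $\theta x^2$ and there is one other direction, the relevant frequency is $2\theta h$. The difficulty is that $h$ must move along progressions with the same difference $q$. To overcome it, we show that $q\Theta(h)$ is approximately spanned by a few polynomials in $h$, and then use simultaneous recurrence for polynomials.

\subsection{Dual functions are predictable}

For a function $F$ on $\ZZ_N$, let $\err_{j,M}(F)$ be the minimum of
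\[\PP_{x\in\ZZ_N,\,h\in\ZZ_N^j}\Big[F(x)\neq\Gamma\big(h,(Z(x+\omega\cdot h))_{\omega\in\{0,1\}^j\setminus\{0\}}\big)\Big]\]
over all functions $Z$ on $\ZZ_N$ with $M$ bits and all functions $\Gamma$. In particular, $\err_{0,M}(F)$ is the distance from $F$ to a constant function. This is a finitary relative of the parallelepiped completion property that characterizes inverse limits of nilsystems \cite{HKM}.

\begin{lemma}\label{predict}
Let $D$ be a dual function and $0<\eta\leq2^{-10k}$. There is a function $F\colon\ZZ_N\to[0,1]$ with at most $2/\eta$ values such that $|F-D|\leq\eta$ and $\err_{k-1,M}(F)\leq\eta$ for all $M\geq\eta^{-12k}$.
\end{lemma}
\begin{proof}
Cut $[0,1]$ at the points of a translate of $\eta\ZZ$. By averaging, we may choose the translate so that $D(x)$ is within $\eta^3$ of a cut for at most $2\eta^2N$ values of $x$. Let $F(x)$ be the left endpoint of the piece containing $D(x)$.

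Put $j=k-1$, $m=\lceil\eta^{-8}\rceil$, and $p=\lceil\eta^{-10}\rceil$. Choose $y$ and $u_{i,l}$ at random in $\ZZ_N$, for $1\leq i\leq j$ and $l\in[p]$. For $\bl\in[p]^j$, set $y_\bl=y+\sum_iu_{i,l_i}$. A \emph{sample} consists of a term of the convex combination defining $D$, drawn according to its weight, and a random $d\in\ZZ_N$. With $d_\bl=d-\sum_iu_{i,l_i}/a_i$, the product
\[f_0(d_\bl)\prod_{i=1}^jf_i(y_\bl+a_id_\bl)\]
has mean $D(y_\bl)$ over the choice of the sample. Average this product over $m$ samples and round the result as above. By Chebyshev's inequality, we obtain $F(y_\bl)$ except with probability $3\eta^2$.

The factor $f_i(y_\bl+a_id_\bl)$ does not depend on $l_i$, and $d_\bl$ does not depend on $y$. So, given $u$ and the samples, all $p^j$ averages are determined by $mjp^{j-1}$ bits. The samples are independent of $(y,u)$. Hence Fano's inequality bounds the entropy of the array $(F(y_\bl))_\bl$, given $u$, by
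\[mjp^{j-1}+15\eta^2\log(1/\eta)\,p^j\leq\eta p^j.\]
By the chain rule and symmetry, $F(y_{\mathbf 0})$ has entropy at most $\eta$ given $u$ and all the other entries. Guessing its most likely value therefore fails with probability at most $\eta$.

We may generate $u$ by writing $u_{i,l}=u_{i,0}+h_i+r_{i,l}$ for $l\geq1$, with $h_i$ and $r_{i,l}$ random. Put $r_{i,0}=0$ and $x=y_{\mathbf 0}$. Fix the $u_{i,0}$ and $r_{i,l}$ so that the failure probability remains at most $\eta$. The pair $(x,h)$ is still uniform. The function $Z(x)=(F(x+\sum_ir_{i,l_i}))_\bl$ has $\eta^{-12k}$ bits, and for $\bl\neq\mathbf0$ the value $F(y_\bl)$ is an entry of $Z(x+\omega\cdot h)$, where $\omega_i=1_{l_i\neq0}$.
\end{proof}

\subsection{Removing a direction}

In this subsection and the next two, $N$ need not be prime except where dual functions are mentioned. A subset of $\TT$ is \emph{dissociated} if it satisfies no nontrivial relation with coefficients in $\{0,\pm1\}$. For finite $\Theta\subseteq\TT$, let $\dim\Theta$ be the largest size of a dissociated subset. Every element of $\Theta$ is a $\{0,\pm1\}$-combination of any maximal dissociated subset. We write $\|q\Theta\|=\max_{\lambda\in\Theta}\|q\lambda\|$.

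Let $V$ be a function on $\ZZ_N$. Choose $t,y_1,\ldots,y_m\in\ZZ_N$ at random, and let $Y=(y_i,V(t+y_i))_{i\leq m}$. For $\lambda\in\frac1N\ZZ/\ZZ$, define
\[\kappa(\lambda)=\EE\big|\EE(e(\lambda t)\mid Y)\big|^2,\qquad\Spec_m(V)=\{\lambda:\kappa(\lambda)\geq1/2\}.\]
Part (b) of the next lemma is a form of Chang's lemma \cite{Cha}. Part (c) combines the sampling method of Croot and Sisask \cite{CS} with a smoothing argument of Sanders \cite{San}.

\begin{lemma}\label{spec}
Let $U$ and $V$ be functions on $\ZZ_N$ with $M$ bits, where $M\geq100$ is an integer.
\begin{enumerate}[(a)]
\item If a translate of $V$ is a function of $V'$, then $\Spec_m(V)\subseteq\Spec_m(V')$.
\item We have $\dim\Spec_m(V)\leq6mM$.
\item If $m=M^6$ and $\|\tau\Spec_m(V)\|\leq4^{-M}$, then every $[0,1]$-valued function $G$ satisfies
\[\big|\EE_{x,y}G(U(x+\tau),V(y),y-x)-\EE_{x,y}G(U(x),V(y),y-x)\big|\leq1/M.\]
\end{enumerate}
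\end{lemma}
\begin{proof}
Translating $V$ does not change $\kappa$, and conditioning on more information cannot decrease it. This gives (a).

For (b), let $\lambda_1,\ldots,\lambda_d\in\Spec_m(V)$ be dissociated. Fix $y_1,\ldots,y_m$, so that $Y$ takes at most $2^{mM}$ values. Put $c_i=\EE(e(\lambda_it)\mid Y)$ and $u_i=\frac12\operatorname{Re}(\overline{c_i}e(\lambda_it))$. If the $c_i$ are replaced by any one of their possible tuples of values, then $\prod_i(1+u_i)$ is positive and has mean $1$ over $t\in\ZZ_N$, by dissociativity. Hence $\EE\prod_i(1+u_i)\leq2^{mM}$. Jensen's inequality and $\log(1+u_i)\geq u_i-u_i^2$ give $\frac14\sum_i\EE|c_i|^2\leq mM\log2$. Averaging over $y_1,\ldots,y_m$, we get $d\leq8mM\log2$.

For (c), define for each value $u$ of $U$ the function $\Phi_u(x)=\EE_yG(u,V(y),y-x)$. The difference in (c) is at most
\[\nu(\tau):=\EE_x\max_u|\Phi_u(x+\tau)-\Phi_u(x)|.\]
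For fixed $x$ and $t$, the average $\frac1m\sum_iG(u,V(t+y_i),y_i-x)$ has mean $\Phi_u(x+t)$. It is determined by $u$, $x$, and $Y$. Let $t'$ be a conditionally independent copy of $t$ given $Y$. Then \eqref{eq:max} gives $\EE\nu(t-t')\leq2M^{-5/2}$, and we have $\EE e(\lambda(t-t'))=\kappa(\lambda)$.

Let $\xi$ be a sum of $2M$ independent copies of $t-t'$, and put $\Phi'_u(x)=\EE_\xi\Phi_u(x+\xi)$. As $\nu$ is subadditive, $\EE_x\max_u|\Phi'_u(x)-\Phi_u(x)|\leq4M^{-3/2}$. Splitting according to the value of $V(y)$ expresses $\Phi_u$ as a sum of at most $2^M$ convolutions of $[0,1]$-valued functions. Its Fourier coefficients therefore have absolute sum at most $2^M$. Passing to $\Phi_u'$ multiplies them by $\kappa^{2M}$, which is at most $4^{-M}$ outside $\Spec_m(V)$. Thus $|\Phi'_u(x+\tau)-\Phi'_u(x)|\leq2^M(2\pi+2)4^{-M}$, and $\nu(\tau)\leq8M^{-3/2}+9\cdot2^{-M}\leq1/M$.
\end{proof}

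A \emph{family} on $\ZZ_N^j$ assigns a finite set $\Theta(h)\subseteq\TT$ to each $h\in\ZZ_N^j$. It has \emph{growth $M$} if $\dim\Theta(h)\leq M$ and
\[\dim\bigcup_{b\in B,\,c\in B'}\Theta(h+(b+c)\be_i)\leq M\max(|B|,|B'|)\]
for all $h$, all coordinate vectors $\be_i$, and all $B,B'\subseteq\ZZ_N$.

A \emph{cube} of side $L$ and step $q\geq1$, in $\ZZ_N^n$ or $\ZZ^n$, is a map $t\mapsto x_0+qt$ on $[L]^n$. We denote it by $x_0+q[L]^n$. Its \emph{random point} is the image of a random $t$. If the cube is itself random, with any distribution, then probabilities refer to both choices. The following lemma, which we prove in Section~\ref{sec:key}, is the heart of the paper.

\begin{lemma}\label{key}
Let $j\geq0$, $M\geq C2^{j^2}$, and $L\geq2^M$ be integers, and let $\Theta$ be a family on $\ZZ_N^j$ with growth $M$. There is a random cube in $\ZZ_N^j$, of side $L$ and step $q\leq L^{M^{O((j+1)^4)}}$, whose random point $h$ is $(1/M)$-close to uniform and satisfies $\|q\Theta(h)\|\leq L^{-3}$ with probability at least $1-1/M$.
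\end{lemma}

We use it to lower the dimension of the parallelepiped by one.

\begin{lemma}\label{step}
Let $j\geq1$, $M\geq C2^{j^2}$, and $L\geq2^{M^{20}}$ be integers, and let $F$ be a function on $\ZZ_N$ with $M$ bits. Define $F_{x,q}$ on $\ZZ_L$ by $F_{x,q}(t)=F(x+qt)$ for $t\in[L]$. Then some $1\leq q\leq L^{M^{O(j^4)}}$ satisfies
\[\EE_{x\in\ZZ_N}\err_{j-1,4^jM}(F_{x,q})\leq\err_{j,M}(F)+4/M.\]
\end{lemma}
\begin{proof}
Let $Z$ and $\Gamma$ attain $\err_{j,M}(F)$, and put $M_1=2^jM$. For $h\in\ZZ_N^{j-1}$, with $\omega$ ranging over $\{0,1\}^{j-1}$, set
\[U_h(x)=(Z(x+\omega\cdot h))_{\omega\neq0},\qquad V_h(y)=(Z(y+\omega\cdot h))_\omega.\]
If we write the last direction as $y-x$, then the prediction for $F(x)$ is $\Gamma(h,y-x,U_h(x),V_h(y))$.

Let $\Theta(h)=\Spec_{M_1^6}(V_h)$. For $b\in B$ and $c\in B'$, the function $y\mapsto V_{h+(b+c)\be_i}(y-b)$ is determined by $y\mapsto(V_h(y+a))_{a\in(-B)\cup B'}$, which has $M_1\max(|B|,|B'|)$ bits. By Lemma~\ref{spec}(a) and (b), the family $\Theta$ has growth $6M_1^7\leq M^{20}$.

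Lemma~\ref{key} gives a random cube with random point $h=g+qu$, where $u\in[L]^{j-1}$. Independently, choose $x,y\in\ZZ_N$ and $t\in[L]$. Whenever $\|q\Theta(h)\|\leq L^{-3}$, we have $\|qt\Theta(h)\|\leq4^{-M_1}$. We may then apply Lemma~\ref{spec}(c) to $(F,U_h)$ and $V_h$, with $G$ the indicator that the prediction fails. It follows that
\begin{equation}\label{eq:moved}
F(x+qt)=\Gamma\big(h,y-x,U_h(x+qt),V_h(y)\big)
\end{equation}
fails with probability at most $\err_{j,M}(F)+3/M$.

Now fix $g,q,x,y$. The right side of \eqref{eq:moved} is a function of $u$ and the values $Z(x+\omega\cdot g+q(t+\omega\cdot u))$ for $\omega\neq0$. This is a prediction for $F_{x,q}(t)$ of the required form, except that the integer $t+\omega\cdot u\in[jL]$ has not been reduced modulo $L$. For $s\in[L]$, let $Z'(s)$ record $\lfloor M_1s/L\rfloor$ and all the values $Z(x+\omega\cdot g+q(s+cL))$ with $c\in[j]$. Then $Z'$ has $4^jM$ bits. Let $s$ and $a$ be the residues of $t+\omega\cdot u$ and $\omega\cdot u$ modulo $L$. We have $t+\omega\cdot u=s+cL$ with $c=\lfloor\omega\cdot u/L\rfloor+1_{s<a}$. So $c$ can be read from $u$ and $Z'(s)$ unless $\lfloor M_1s/L\rfloor=\lfloor M_1a/L\rfloor$, which has probability at most $2/M_1$. Summed over $\omega$, this adds at most $1/M$ to the error. Since $q$ is independent of $x$, some value of $q$ is as required.
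\end{proof}

\begin{proof}[Proof of Lemma~\ref{dual}]
For a function $F$ on $\ZZ_N$, choose disjoint $\ell$-APs in $[N]$ and label each with a value of $F$. Call $x$ \emph{correct} if it lies in a progression labeled $F(x)$. Let $\osc(F)$ be the least possible proportion of points that are not correct. In the notation of Lemma~\ref{step},
\begin{equation}\label{eq:tile}
\osc(F)\leq\EE_x\osc(F_{x,q})+qL/N.
\end{equation}
Indeed, all but $qL$ values of $x$ have $x+q[L]\subseteq[N]$. Those of these progressions with a given value of $\lfloor x/q\rfloor$ modulo $L$ are disjoint. Making the best choice inside each of them and averaging over the $L$ values gives \eqref{eq:tile}.

Let $M=\lceil C\eta^{-12k}\rceil$ and $E=M^{Ck^4}$. For $0\leq j<k$, put $M_j=4^{k(k-1-j)}M\leq M^2$ and $L_j=\ell^{E^{j+1}}$. We claim that for every $N\geq L_j$, every function $F$ on $\ZZ_N$ with $M$ bits satisfies
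\[\osc(F)\leq\err_{j,M_j}(F)+5(j+1)/M.\]
For $j=0$, cut $[N]$ into intervals of length $\ell$. For $j\geq1$, apply Lemma~\ref{step} with $M_j$ and $L_{j-1}$, and then use \eqref{eq:tile} and the induction hypothesis. Our choice of $E$ ensures that $L_{j-1}\geq2^{M_j^{20}}$ and $qL_{j-1}/L_j\leq1/M$.

As $E^k=\eta^{-O(k^6)}$, the claim applies with $j=k-1$ to the function $F$ of Lemma~\ref{predict}, and gives $\osc(F)\leq2\eta$. Let $D'$ equal the label on each progression and zero elsewhere.
\end{proof}

\subsection{Polynomials on cubes}

To prove Lemma~\ref{key}, we need Weyl's estimate and Schmidt's theorem on simultaneous recurrence \cite{Sch}; see also \cite[Appendix A]{GT}. Both are known. We include proofs because the dependence on the degree matters here.

\begin{lemma}\label{weyl}
Let $P$ be a real polynomial of degree at most $r$, where $r\geq1$, and let $\theta$ be its coefficient of degree $r$. Suppose that $|\sum_{n\in J}e(P(n))|\geq\gamma Q$ for an interval $J\subseteq\{1,\ldots,Q\}$, where $0<\gamma\leq1/2$. With $W=\gamma^{-(16r)^r}$, some integer $1\leq a\leq W$ satisfies $\|a\theta\|\leq W/Q^r$.
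\end{lemma}
\begin{proof}
For $r=1$, sum the geometric series. For $r\geq2$, let $W'$ be the bound for degree $r-1$ and parameter $\gamma^2/4$, and put $\sigma=\gamma^2/(8W')$. Then $(8W'/\sigma)^r\leq(W')^{4r}\leq W$. We may assume that $Q>8W'/\sigma$, as otherwise $a=1$ works.

Squaring the sum shows that $|\sum_{n\in J\cap(J-h)}e(P(n+h)-P(n))|\geq\gamma^2Q/4$ for at least $\gamma^2Q/8$ values $1\leq h\leq Q$. By induction and the pigeonhole principle, there is an $a'\leq W'$ such that $\beta=a'r\theta$ satisfies $\|h\beta\|\leq\eps:=W'/Q^{r-1}$ for at least $\sigma Q$ values of $h$. Two of them differ by some $a''\leq2/\sigma$, so $\rho:=\|a''\beta\|\leq2\eps$.

Suppose that $\rho>0$. Along a residue class modulo $a''$, the point $h\beta$ moves in steps of length $\rho$. It visits $[-\eps,\eps]$ at most $\rho Q/a''+2$ times, for at most $4\eps/\rho$ terms each time. Hence $\sigma Q\leq4\eps Q+8a''\eps/\rho$. Since $\eps\leq\sigma/8$, we get $\rho\leq32\eps/(\sigma^2Q)\leq W/Q^r$. So $a=a'a''r$ works, whether or not $\rho=0$.
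\end{proof}

\begin{lemma}\label{schmidt}
For $\theta\in\TT^d$, $r\geq1$, and $0<\eps\leq1/2$, there is an integer $1\leq q\leq(d/\eps)^{C(16r)^rd^2}$ with $\|q^r\theta_i\|\leq\eps$ for all $i$.
\end{lemma}
\begin{proof}
Let $H=\lceil d/\eps^2\rceil$, $K=(dH)^d$, and $W=(2K)^{(16r)^r}$. Suppose that no $q\leq W^{4d+5}$ works. Consider $\psi(x)=\prod_{i=1}^d|\EE_{n\in[H]}e(nx_i)|^{2d}$. Its Fourier coefficients are nonnegative, sum to $1$, and are supported on $\Xi=\{-dH,\ldots,dH\}^d$. Its constant term is at least $1/K$. If some $\|x_i\|$ exceeds $\eps$, then $\psi(x)\leq(2H\eps)^{-2d}\leq1/(4K)$.

Put $Q_s=W^{4(d+1-s)}$. For $s=0,\ldots,d+1$, we find a positive integer $a\leq W^{2s}$ and linearly independent $\xi_1,\ldots,\xi_s\in\Xi$ with $\|a^r\xi_i\cdot\theta\|\leq(W^3Q_s)^{-r}$. This is trivial for $s=0$ and absurd for $s=d+1$.

Given these data for some $s\leq d$, let $\Delta$ be the absolute value of a nonzero $s\times s$ minor of $(\xi_1,\ldots,\xi_s)$, with $\Delta=1$ if $s=0$. By Cramer's rule, each $\xi\in\Xi$ in their span satisfies $\Delta\xi=\sum n_i\xi_i$ with integers $n_i$, where $\Delta$ and $\sum|n_i|$ are at most $K^3\leq W$. For such $\xi$ and all $n\leq Q_s$, we have $\|(a\Delta n)^r\xi\cdot\theta\|\leq1/4$. These frequencies therefore contribute at least $1/K$ to the real part of $\EE_{1\leq n\leq Q_s}\psi((a\Delta n)^r\theta)$, while the whole average is at most $1/(4K)$. So some $\xi\in\Xi$ outside the span has $|\EE_ne((a\Delta n)^r\xi\cdot\theta)|\geq1/(2K)$. Lemma~\ref{weyl} gives $a'\leq W$ with $\|a'(a\Delta)^r\xi\cdot\theta\|\leq W/Q_s^r$. We continue with $\xi_{s+1}=\xi$ and with $a\Delta a'$ in place of $a$.
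\end{proof}

A \emph{multi-affine polynomial} is a function $\ZZ^n\to\TT$ of the form $\sum_J\theta_J\prod_{i\in J}t_i$. We will use the following observation. If a cube of side $L'$ and step $q'$ is chosen uniformly among those contained in $[L]^n$, then its random point is $(nq'L'/L)$-close to uniform on $[L]^n$.

\begin{lemma}\label{flatten}
Let $j,T\geq1$ and $L_0\geq2^jT$ be integers. There is an integer $L_1$ with $L_0\leq L_1\leq L_0^{(2^{j^2}T)^{O(j)}}$ such that the following holds. Given $T$ multi-affine polynomials on $\ZZ^n$, each involving at most $j$ variables, there is a random cube in $[L_1]^n$, of side $L_0$ and step $q\leq L_1$, on which $\|qP\|\leq L_0^{-2}$ for each given polynomial $P$. Its random point is $((j+1)n/L_0)$-close to uniform on $[L_1]^n$.
\end{lemma}
\begin{proof}
Let $E=(2^{j^2}T)^C$, $\ell_{-1}=L_0$, $\ell_r=\ell_{r-1}^E$, and $L_1=\ell_j$. For $r=j,\ldots,-1$, we construct a random cube of side $\ell_r$ and some step $q$, on which each $qP$ is within $\ell_r^{-2}$ of a multi-affine polynomial of degree at most $r$. This polynomial is in the parameters of the cube and involves at most $j$ of them; degree $-1$ means that it is zero. We start from $[L_1]^n$.

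At stage $r\geq0$, there are at most $2^jT$ coefficients $\theta$ of degree $r$. Lemma~\ref{schmidt} gives $q'\leq\ell_{r-1}^{E/2}$ with $\|(q')^{r+1}\theta\|\leq\ell_{r-1}^{-j-4}$ for all of them. Restrict the parameters to a random cube of side $\ell_{r-1}$ and step $q'$ contained in $[\ell_r]^n$, and multiply each approximating polynomial by $q'$. Its coefficients of degree $r$ become $(q')^{r+1}\theta$. Dropping these terms leaves an error of at most $q'\ell_r^{-2}+2^j\ell_{r-1}^{-4}\leq\ell_{r-1}^{-2}$. The distribution of the random point changes by at most $n/L_0$ at each stage.
\end{proof}

\subsection{Families of linear growth}\label{sec:key}

For $\Lambda\subseteq\TT$, let $\langle\Lambda\rangle_H$ be the set of integer combinations $\sum_{\lambda\in\Lambda}n_\lambda\lambda$ with $\sum|n_\lambda|\leq H$. Write $y^{i\to a}$ for the point $y$ with its $i$th coordinate replaced by $a$. We first replace $\Theta$ by a family that is subadditive in each coordinate.

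\begin{lemma}\label{split}
Let $j\geq1$ and $M\geq C2^{j^2}$ be integers, and let $\Theta$ be a family on $\ZZ_N^j$ with growth $M$. There is a family $\Lambda$ of sets of size at most $R=M^{20j}$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\Theta(y)\subseteq\langle\Lambda(y)\rangle_M$ for all but a proportion $M^{-2}$ of the points $y$.
\item Negating a coordinate of $y$ does not change $\Lambda(y)$.
\item For each $i$, all but a proportion $2^{-M/2}$ of the pairs $(y,a)\in\ZZ_N^j\times\ZZ_N$ satisfy
\begin{equation}\label{eq:split}
\Lambda(y)\subseteq\big\langle\Lambda(y^{i\to a})\cup\Lambda(y^{i\to y_i-a})\big\rangle_R.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $M$ functions $\phi$ with $\phi(y)\in\Theta(y)\cup\{0\}$, whose values at each $y$ include a maximal dissociated subset of $\Theta(y)$. Let $K=M^5$. A \emph{random $i$-grid at $y$} is the array of points $y+(b_t+c_l)\be_i$, for $t,l\in[K]$, where $b_0=c_0=0$ and the other $b_t,c_l$ are random. It \emph{recovers} $\phi(y)$ if $\phi(y)$ is a $\{0,\pm1\}$-combination of the values of $\phi$ at the other $K^2-1$ cells.

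We modify each $\phi$ as follows. As long as there are $y$ and $i$ such that a random $i$-grid at $y$ recovers $\phi(y)$ with probability less than $1/2$, reset $\phi(y)$ to $0$ and charge $y$ to $i$. This terminates, since the value $0$ is always recovered.

Suppose that a proportion $\sigma$ of the points is charged to $i$. Take a random $i$-grid at a random point. Seen from any of its cells, it is again a random $i$-grid at a random point. Mark a cell if its point was charged to $i$ and, just before that happened, its value was not recovered by this grid. The expected number of marked cells is at least $\sigma K^2/2$. The marked cells have distinct points, and their original values are distinct and dissociated: in any nontrivial relation, the value that was reset first would have been recovered from the others. So at most $MK$ cells are marked, and $\sigma\leq2M/K$. Altogether, the proportion of points at which some $\phi$ was reset is at most $2jM^2/K\leq M^{-2}$.

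Next choose $M$ independent \emph{blocks}, each consisting of random elements $s_t,s'_t\in\ZZ_N$ for $1\leq t<K$. Let $S$ consist of $0$ and all these elements. Let $\Lambda(y)$ be the set of values of the modified functions $\phi$ at the points $v$ with
\[v_i\in(y_i+S)\cup(-y_i+S)\cup(S+S-S)\quad\text{for all }i.\]
Then (a) and (b) hold. An element of $\Lambda(y)$ is described by a choice of $\phi$, of signs, and of indices of elements of $S$. There are at most $R$ descriptions, and each involves at most $3j$ blocks.

Fix $y$, $i$, $a$, and a description of an element $\phi(v)$, and condition on the blocks involved. If $v_i\in S+S-S$, then $\phi(v)\in\Lambda(y^{i\to a})$. Otherwise $v_i=\pm y_i+s$ with $s\in S$. For any other block, use the same sign to define $b_t=\pm a+s_t-v_i$ and $c_l=\pm(y_i-a)+s'_l-v_i$ for $t,l\geq1$. This is a random $i$-grid at $v$, and
\[v_i+b_t=\pm a+s_t,\qquad v_i+c_l=\pm(y_i-a)+s'_l,\qquad v_i+b_t+c_l=s_t+s'_l-s.\]
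So the values of $\phi$ at its other cells lie in $\Lambda(y^{i\to a})\cup\Lambda(y^{i\to y_i-a})$. Different blocks give independent grids, each recovering $\phi(v)$ with probability at least $1/2$. As $K^2\leq R$, the inclusion \eqref{eq:split} fails with probability at most $R2^{3j-M}\leq2^{-M/2}/j$. Some choice of the blocks therefore satisfies (c) for every $i$.
\end{proof}

The next lemma says that if the decompositions given by \eqref{eq:split} are essentially unique, then their terms are additive in each coordinate. Fix $I\subseteq\{1,\ldots,j\}$ and values for the coordinates outside $I$, and regard $\Lambda$ as a family on $\ZZ_N^I$.

A \emph{word} in a list of points of $\ZZ_N^I$ chooses one member of the list for each $i\in I$. It determines a point, whose $i$th coordinate is that of the chosen member. Different words are kept distinct even if their points coincide, and the word that always chooses $y$ is denoted by $y$. An \emph{expansion} of $\lambda\in\TT$ in the list, of \emph{height} $H$, is a representation $\lambda=\sum_v\lambda_v$ with one term $\lambda_v\in\langle\Lambda(v)\rangle_H$ for each word $v$.

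For $s,y\in\ZZ_N^I$ and $\mu\in\Lambda(s)$, fix an expansion of $\mu$ in $y,s-y$ of height $R^j$, and let $f_{s,\mu}(y)$ be its term at the word $y$. If there is no such expansion, put $f_{s,\mu}(y)=0$.

Given $b,c,d\in\ZZ_N^I$, a \emph{subsum} in coordinate $i$ is one of the seven formal sums of a nonempty subset of $b_i,c_i,d_i$. We call the triple $(b,c,d)$ \emph{$(q,\eps)$-good} if
\begin{enumerate}[(i)]
\item the inclusion \eqref{eq:split} holds whenever $i\in I$, each coordinate of $y$ in $I$ is a subsum, and $a$ is a subsum in coordinate $i$ formally different from $y_i$; and
\item every expansion $0=\sum_v\lambda_v$ in $b,c,d$ of height $R^{5j}$ satisfies $\|q\lambda_v\|\leq\eps$ for all $v$.
\end{enumerate}

\begin{lemma}\label{good}
Let $(b,c,d)$ be $(q,\eps)$-good, and put $s=b+c+d$.
\begin{enumerate}[(a)]
\item For $\mu\in\Lambda(s)$ and $i\in I$, we have $\big\|q\big(f_{s,\mu}(b)+f_{s,\mu}(b^{i\to c_i})-f_{s,\mu}(b^{i\to b_i+c_i})\big)\big\|\leq4\eps$.
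\item For $\lambda\in\Lambda(b)$, there are integers $n_\mu$ with $\sum|n_\mu|\leq R^j$ and $\big\|q\big(\lambda-\sum_{\mu\in\Lambda(s)}n_\mu f_{s,\mu}(b)\big)\big\|\leq2R^j\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that the coordinates of $y$ are subsums. Say that a word $v$ in $b,c,d$ is \emph{below} $y$ if $v_i$ is a summand of $y_i$ for each $i$. Applying (i) at most twice in each coordinate, we can \emph{refine} any element of $\langle\Lambda(y)\rangle_H$ to an expansion in $b,c,d$ of height $HR^{2j}$ that uses only words below $y$. In particular, fix an expansion $\mu=\sum_v\mu_v$ of height $R^{2j}$ for each $\mu\in\Lambda(s)$.

Let $y$ be $b$, $b^{i\to c_i}$, or $b^{i\to b_i+c_i}$. By (i), the expansion defining $f_{s,\mu}(y)$ exists. Refining its terms gives a second expansion $\mu=\sum_v\mu'_v$, of height $R^{3j}$. Each word in $b,c,d$ is below exactly one word in $y,s-y$, so $f_{s,\mu}(y)$ is the sum of the $\mu'_v$ with $v$ below $y$. By (ii), $\|q(\mu_v-\mu'_v)\|\leq\eps$ for all $v$. Writing $b'=b^{i\to c_i}$, we see that the three values of $qf_{s,\mu}(y)$ are within $\eps$, $\eps$, and $2\eps$ of $q\mu_b$, $q\mu_{b'}$, and $q(\mu_b+\mu_{b'})$, respectively. This proves (a).

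For (b), use (i) and Lemma~\ref{split}(b) to expand $\lambda$ in $s,c+d$ with height $R^j$. Write the term at the word $s$ as $\sum n_\mu\mu$, and substitute the fixed expansions of the elements $\mu$. Refine all the other terms. Their words have a coordinate $c_i+d_i$, so $b$ is not below them. We obtain an expansion of $\lambda$ of height $2^jR^{3j}$ whose term at $b$ is $\sum n_\mu\mu_b$. But $\lambda$ also has the expansion whose only term is $\lambda$ itself, at $b$. By (ii), $\|q(\lambda-\sum n_\mu\mu_b)\|\leq\eps$. Since $\|q(\mu_b-f_{s,\mu}(b))\|\leq\eps$, part (b) follows.
\end{proof}

We prove Lemma~\ref{key} by letting more and more coordinates move. Once $q$ nearly annihilates $\Lambda$ when fewer than $l$ coordinates move, condition (ii) will follow when $l$ coordinates move. The same family $\Lambda$ is used at every stage, so the complexity does not grow.

\begin{proof}[Proof of Lemma~\ref{key}]
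For $j=0$, apply Dirichlet's approximation theorem to a maximal dissociated subset of $\Theta$. So let $j\geq1$, and take $\Lambda$ and $R$ from Lemma~\ref{split}. Put
\[\rho=M^{-C_0},\qquad m=R^3\rho^{-2},\qquad n=2m+1,\]
where the absolute constant $C_0$ is an integer chosen below. As $M\geq C2^{j^2}$, every quantity of the form $M^{O(j^2)}$ that we meet is less than $2^{M/2}$.

We work with two $j\times n$ arrays $x$ and $z$ over $\ZZ_N$. For $I\subseteq\{1,\ldots,j\}$, let $y_I\in\ZZ_N^j$ be the point whose $i$th coordinate is a random entry of row $i$ of $x$ if $i\in I$, and of row $i$ of $z$ otherwise. A \emph{scheme} of level $l$, side $L'$, and error $\eta$ is a joint distribution of an array $z$ and a cube of side $L'$ in $\ZZ_N^{jn}$, whose step $q$ and random point $x$ have two properties:
\begin{itemize}
\item $(x,z)$ is $\eta$-close to uniform;
\item $\PP(\|q\Lambda(y_I)\|>1/L')\leq\eta$ for each $I$ with $|I|<l$.
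\end{itemize}
A random $z$ and a random translate of $[L']^{jn}$ form a scheme of level $0$ and error $\rho$, for any $L'$.

\begin{claim}
For each $L_0\geq2^M$, there is an $L_2$ with $L_0\leq L_2\leq L_0^{M^{O(j^3)}}$ such that the following holds. A scheme of level $l$, side $L_2$, and error $\eta\geq\rho$ yields a scheme of level $l+1$, side $L_0$, and error $2^{O(j)}\eta$, in which the step is multiplied by at most $L_2$. The constant in $2^{O(j)}$ does not depend on $C_0$.
\end{claim}

Applying the claim $j+1$ times gives a scheme of level $j+1$, side $L^4$, and step at most $L^{M^{O(j^4)}}$. Its error $2^{O(j^2)}\rho$ is at most $M^{-2}$ if $C_0$ is large. Project its cube onto one random entry of each row, and pass to a random subcube of side $L$ with the same step. The random point $h$ of this cube is $2M^{-2}$-close to uniform. By Lemma~\ref{split}(a), we have $\|q\Theta(h)\|\leq M/L^4\leq L^{-3}$ except with probability $4M^{-2}$. So it remains to prove the claim.

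Let $L_1$ be given by Lemma~\ref{flatten} with $T=2^jn^{3j}R=M^{O(j^2)}$. Put
\[L_2=L_1^{j+4},\qquad H=R^{5j},\qquad\eps=3^jH/L_2.\]
Let $q,x,z$ come from the given scheme, and fix $I$ with $|I|\leq l$. For $i\in I$, let $b_i,c_i,d_i$ be the entries at three distinct random positions in row $i$ of $x$. For $i\notin I$, fix the $i$th coordinate at a random entry of row $i$ of $z$. Put $s=b+c+d$. From now on, good means $(q,\eps)$-good.

\medskip
\noindent\emph{Step 1: the triple $(b,c,d)$ is good except with probability $2^{O(j)}\eta$.}
If $(x,z)$ is uniform, then so is each pair $(y,a)$ in condition (i). Hence (i) fails with probability at most $j7^{j+1}2^{-M/2}+\eta$.

For (ii), call a pair $(c',d')$ of points of $\ZZ_N^I$ \emph{bad} if some expansion $0=\sum_v\lambda_v$ in $b,c',d'$ of height $H$ has $\|q\lambda_b\|>\eps$. Given $b$ and the fixed coordinates, the set of bad pairs depends on $q$ only through $\{\lambda\in\langle\Lambda(b)\rangle_H:\|q\lambda\|\leq\eps\}$. This set is determined by the position of $(q\mu)_{\mu\in\Lambda(b)}$, viewed in $[0,1)^{|\Lambda(b)|}$, relative to $H^{O(R)}$ hyperplanes. Any $p$ hyperplanes in $\RR^R$ determine at most $(2p+1)^R$ sign patterns. So, as $q$ ranges over all integers, there are at most $H^{O(R^2)}\leq e^{R^3}/2$ possible sets of bad pairs.

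Order the $n$ positions in each row at random. Use the first position for $b$ and the fixed coordinates. The other positions in the rows of $I$, taken two at a time, give a list of $m$ pairs $(c',d')$ read from $x$ and a list of $m$ pairs read from $z$. Consider the maximum, over all integers $q$, of the difference between the proportions of bad pairs in the two lists. If $(x,z)$ is uniform, then all these pairs are independent and uniform given $b$ and the fixed coordinates, so the maximum has expectation at most $2\rho$ by \eqref{eq:max}. In our scheme its expectation is therefore at most $2\rho+\eta$.

By the choice of $\eps$, a pair can be bad only if $\|q\Lambda(v)\|>1/L_2$ for some word $v\neq b$. If the pair is read from $z$, then each such word is distributed, jointly with $q$, as $y_J$ for some $J\subsetneq I$. So a pair read from $z$ is bad with probability at most $3^j\eta$. Consequently $(c,d)$ is bad with probability at most $(3^j+3)\eta$. Permuting the three chosen positions within each row preserves their distribution, so the same bound holds with any word in the role of $b$. Thus (ii) fails with probability at most $3^j(3^j+3)\eta$.

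\medskip
\noindent\emph{Step 2: the frequencies are spanned by polynomials.}
For $\mu\in\Lambda(s)$ and $t\in\ZZ^I$, put $g_\mu(t)=qf_{s,\mu}(b+qt)$. Let $P_\mu$ be the multi-affine polynomial that agrees with $g_\mu$ on $\{0,1\}^I$. We show that for each fixed $t\in[L_1]^I$, except with probability $2^{O(j)}\eta$, every $\lambda\in\Lambda(b+qt)$ satisfies
\begin{equation}\label{eq:poly}
\Big\|q\lambda-\sum_\mu n_\mu P_\mu(t)\Big\|\leq L_1^{-3}\quad\text{for some integers $n_\mu$ with }\sum_\mu|n_\mu|\leq R^j.
\end{equation}

Shifting $3j$ of the parameters of $x$ by fixed amounts of size at most $6L_1$ changes its distribution, given the cube and $z$, by at most $18jL_1/L_2\leq\rho$. So each correspondingly shifted triple is also good except with probability $\eta'=2^{O(j)}\eta$.

Fix $i\in I$, $\tau\in[L_1]$, and $t'\in[L_1]^I$ with $t'_i=0$. For $\sigma,\sigma'\in[3L_1]$, consider the triple
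\[\big(b+qt'+q\sigma\be_i,\quad c+q\sigma'\be_i,\quad d-qt'-q(\sigma+\sigma')\be_i\big),\]
which has sum $s$. Call $(\sigma,\sigma')$ \emph{exceptional} if this triple is not good. By Markov's inequality, except with probability $1800\eta'$, there are at most $L_1^2/100$ exceptional pairs, and each of $0,1,\tau$ is the first entry of at most $L_1/100$ of them. Assume this, and fix $\mu$. Put
\[u(\sigma)=g_\mu(t'+\sigma\be_i),\qquad u'(\sigma')=qf_{s,\mu}\big((b+qt')^{i\to c_i+q\sigma'}\big).\]
By Lemma~\ref{good}(a), on pairs that are not exceptional, $u(\sigma)+u'(\sigma')$ is within $4\eps$ of a function of $\sigma+\sigma'$.

We now argue as in linearity testing \cite{BLR}. For each $a\in[L_1]$, choose $\sigma\in[L_1]$ such that at most $L_1/50$ exceptional pairs have first entry $\sigma$ or $\sigma+a$. This is possible by averaging, and we take $\sigma=0$ when $a\in\{1,\tau\}$. Put $\beta(a)=u(\sigma+a)-u(\sigma)$. Comparing the pairs $(\sigma+a,\sigma')$ and $(\sigma,\sigma'+a)$ shows that
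\[\|u'(\sigma'+a)-u'(\sigma')-\beta(a)\|\leq8\eps\]
for all but $L_1/50$ values $\sigma'\in[2L_1]$. For $a<\tau$, we can therefore find $\sigma'\in[L_1]$ such that this holds at each of $(\sigma',a+1)$, $(\sigma',a)$, and $(\sigma'+a,1)$. Hence $\|\beta(a+1)-\beta(a)-\beta(1)\|\leq24\eps$. Summing over $a$ gives, for all $\mu$ at once,
\begin{equation}\label{eq:line}
\big\|u(\tau)-u(0)-\tau(u(1)-u(0))\big\|\leq24L_1\eps.
\end{equation}

Let $A_i$ replace a function on $\ZZ^I$ by its affine interpolation in coordinate $i$ from the values at $0$ and $1$. Then
\[g_\mu-P_\mu=\sum_{i\in I}\Big(\prod_{i'\in I,\,i'<i}A_{i'}\Big)(1-A_i)g_\mu.\]
At $t$, this is an integer combination of fewer than $2^j$ expressions of the kind bounded in \eqref{eq:line}, with coefficients of size at most $L_1^{j-1}$. So $\|g_\mu(t)-P_\mu(t)\|\leq24(2L_1)^j\eps$ for all $\mu$, except with probability $2^{O(j)}\eta$. Now apply Lemma~\ref{good}(b) to $(b+qt,c,d-qt)$, which is good except with probability $\eta'$. The total error is at most $R^j(2+24(2L_1)^j)\eps\leq L_1^{j+1}/L_2$. This proves \eqref{eq:poly}.

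\medskip
\noindent\emph{Step 3: the new scheme.}
Condition on $z$, the cube, and $x$. Consider the polynomials $P_\mu$ for all $I$ with $|I|\leq l$, all choices of positions, and all $\mu$. Regard each as a polynomial on $\ZZ^{jn}$ in the variables at the positions of $b$. There are at most $T$ of them, so Lemma~\ref{flatten} gives a random cube $\mathcal Q$ of side $L_0$ and step $q'\leq L_1$. Our new scheme consists of $z$ and the cube $x+q\mathcal Q$, which has step $qq'$.

Its random point is $x+qt$, where $t$ is $\rho$-close to uniform on $[L_1]^{jn}$ given all earlier choices. Since $jnL_1/L_2\leq\rho$, the pair $(x+qt,z)$ is $(\eta+2\rho)$-close to uniform. The new point $y_I$ is distributed as $b$ shifted by $q$ times the corresponding entries of $t$. So, except with probability $2^{O(j)}\eta+\rho$, every $\lambda\in\Lambda(y_I)$ satisfies \eqref{eq:poly}, and hence
\[\|qq'\lambda\|\leq q'L_1^{-3}+R^jL_0^{-2}\leq1/L_0.\]
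This proves the claim and the lemma.
\end{proof}

This completes the proofs of Lemmas~\ref{dual} and~\ref{increment}. It remains to iterate the density increment.

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{density}]
Let $E=\lceil(4/\delta)^{Ck^7}\rceil$ and $r=\lceil9k\log(2/\delta)\rceil$. By Bertrand's postulate, there are primes $N_0,\ldots,N_r$ with $N_r=2$ and $N_i^E\leq N_{i-1}\leq N_i^{2E}$. Then
\[\log N_0\leq(2E)^r=\exp\big(O(k^8\log^2(2/\delta))\big).\]
Suppose that $N\geq N_0$ and that $A\subseteq\{1,\ldots,N\}$ has density at least $\delta$ and no $k$-AP. Some interval of length $N_0$ contains at least $\delta N_0/2$ elements of $A$. We apply Lemma~\ref{increment} with $\ell=N_1,\ldots,N_r$ in turn, each time identifying the resulting progression with $[N_i]$. At the end the density exceeds $(1+\frac1{8k})^r\delta/2\geq1$, which is impossible. This proves Theorem~\ref{density}. Theorem~\ref{main} follows by applying it to the larger color class, the cases $k\leq2$ being trivial.
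\end{proof}

We close with some consequences and limitations of the argument.

\begin{remark}
Taking $\delta=1/r$ bounds the $r$-color van der Waerden number by $\exp\exp(O(k^8\log^2r))$. We can also bound the canonical van der Waerden number $H(k)$, the least $N$ such that every coloring of $\{1,\ldots,N\}$ has a monochromatic or rainbow $k$-AP, by following Erd\H{o}s and Graham \cite{EG}. If every color has density less than $k^{-3}$, then fewer than $N^2/(4k)$ progressions repeat a color, and some $k$-AP is rainbow. Hence $H(k)\leq\exp\exp(O(k^8\log^2k))$.
\end{remark}

\begin{remark}
Theorem~\ref{density} says that a subset of $\{1,\ldots,N\}$ with no $k$-AP has density at most $2\exp(-ck^{-4}\sqrt{\log\log N})$. This contains the bound of Leng, Sah, and Sawhney \cite{LSS}. For fixed $k$ and large $N$, it is much weaker than the quasipolynomial bound of \cite{OAI2}. Its strength is the uniformity in $k$: every set of density $1/2$ contains a progression of length $c(\log\log N)^{1/8}$.
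\end{remark}

\begin{remark}
We have not optimized the exponent $8$. Going below a double exponential would need a further idea, since Lemma~\ref{increment} requires accuracy exponentially small in $k$, and the bound on $\log N$ in Lemma~\ref{dual} is a power of the reciprocal of that accuracy. Together with \cite{OAI1}, Theorem~\ref{main} gives $\log k\leq\log\log w(k)\leq O(k^8)$ for large $k$. We do not determine the true order.
\end{remark}

\end{document}
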